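# Spectral sequences from HOMFLY-PT and sl(N) homology to knot Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dowlin's conjecture that, for every link and every $N$, there is a spectral sequence from $\mathfrak{sl}_N$ homology to knot Floer homology. We also construct, over any field, a single spectral sequence from HOMFLY-PT homology to knot Floer homology with the degrees predicted by Dunfield, Gukov and Rasmussen. The proof identifies the full knot Floer complex with the matrix factorization of a monomial ideal in a toric ring, and then compares that ring with Soergel bimodules.

## 1. Introduction

Sartori [S] categorified representations of $U_q(\mathfrak{gl}(1|1))$ using category $\mathcal O$. His motivation was that knot Floer homology had no counterpart in representation theory. Lauda and Manion [LM] later related his algebras to bordered Floer algebras. The link invariants built from the same representation theory, in the form of Soergel bimodules, are the Khovanov–Rozansky homologies [KR, Kh]. Three conjectures describe their relation to knot Floer homology.

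1. Dunfield, Gukov and Rasmussen [DGR] predicted a differential of degree $(\mathsf a,\mathsf q,\mathsf t)=(-2,0,-3)$ leading from reduced HOMFLY-PT homology $\overline H(K)$ to $\widehat{HFK}(K)$. Since [R], this has been understood to mean a spectral sequence.
2. Manolescu [M] conjectured that the Tor groups in the untwisted Ozsváth–Szabó cube of resolutions are naturally isomorphic to those in the Khovanov–Rozansky cube.
3. Dowlin [D2, Conjecture 1.6] defined versions $HFK_N$ and $\widehat{HFK}_N$ of knot Floer homology, and conjectured spectral sequences to them from unreduced and reduced $\mathfrak{sl}_N$ homology.

**Previous results.** For (1), Beliakova, Putyra, Robert and Wagner [BPRW] connected the two theories in characteristic zero by two successive spectral sequences through $\mathfrak{gl}_0$ homology. This gives a bigraded rank inequality. For (2), Manolescu treated $\mathrm{Tor}_0$, and Dowlin [D1] proved equality of graded dimensions, leaving naturality open. For (3), Dowlin [D3] constructed the spectral sequence from reduced Khovanov homology ($N=2$) over $\mathbb Q$, and Nahm [N] constructed one over $\mathbb F_2$. Together with [We], Dowlin's theorem gives an ungraded rank inequality for all $N\ge 2$. The conjecture itself was open for every $N\ge3$; see [Wl].

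**New results.** Let $L$ be an oriented link with a marked component. Write $M$ and $A$ for the Maslov and Alexander gradings.

**Theorem A.** *For every $N\ge1$ there are spectral sequences over $\mathbb Q$*
$$\overline H_N(L)\Rightarrow\widehat{HFK}_N(L),\qquad H_N(L)\Rightarrow HFK_N(L).$$
*Up to an overall shift, they carry the grading (quantum degree) $+\,N\cdot$(homological degree) to $\mathrm{gr}_N=-NM+2(N-1)A$. For a knot $K$ and $N\geq2$, the first converges to $\widehat{HFK}(K)$, with no shift.*

**Theorem B.** *Let $\Bbbk$ be any field.*

1. *There is a spectral sequence from middle HOMFLY-PT homology $H(L)$ to $HFK^-(L)$.*
2. *For a knot there is a spectral sequence with $E_2=\overline H(K)$ whose differential $d_{k+1}$ has degree $(-2k,0,-2k-1)$. Its limit is $\widehat{HFK}(K)$, with $A=\mathsf q/2$ and $M=\mathsf t-\mathsf a$.*
3. *The module $\overline H(K)\otimes\Bbbk[U,V]$ has a differential, strictly lowering $\mathsf a$, which makes it quasi-isomorphic to the full knot Floer complex.*

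Both follow from a toric model for the knot Floer complex (Theorem 3) and a natural isomorphism between Manolescu's groups and the HOMFLY-PT groups (Theorem 6). We construct our own cube on Manolescu's groups, and do not compare its maps with the holomorphic maps of [OS2]. We do not prove that the intermediate pages are link invariants, or that the sequence in B(2) collapses at $E_3$.

We borrow planar Heegaard diagrams from [OSS, OS2], a filtration by cycles from [D1], the Wu–Rasmussen induction on braid graphs from [R], and localization at height-one primes from [So].

## 2. Conventions and tools

### 2.1. Khovanov–Rozansky homology

Let $D$ be a diagram of $L$ as a braid on $n\ge2$ strands, drawn upwards and closed clockwise, with writhe $w$. By inserting cancelling crossings, assume that any two adjacent positions share at least two crossings.

Each edge carries a variable. At a crossing, $c,d$ are the left and right incoming edges and $a,b$ the left and right outgoing edges. Put $\ell=a+b-c-d$. The closure edges are $x_1,\dots,x_n$, and $P=\Bbbk[x_1,\dots,x_n]$. We may assume that $U=x_1$ lies on the marked component. For a polynomial $W$, put $W[x,y]=(W(x)-W(y))/(x-y)$.

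A *resolution* $S$ replaces each crossing by a four-valent vertex (singular) or by two bivalent vertices (smooth). Its cube degree $j$ is the number of singular negative crossings minus the number of singular positive ones. Let $B(S)$ be the corresponding product of the bimodules $B_k=P\otimes_{P^{s_k}}P$. The cube maps are multiplication $B_k\to P$ at positive crossings, and $P\to B_k$, $1\mapsto c-b$, at negative crossings.

Let $HH(S)$ be the homology of $B(S)\otimes\Lambda(\theta_1,\dots,\theta_n)$, where $\theta_k\mapsto x_k-x_k'$ is the difference of the two actions. It has an exterior degree $i$ and an internal degree $\deg$. Edge variables and the $\theta_k$ have $\deg=1$, the cube maps preserve $\deg$, and the all-smooth resolution is unshifted.

Multiplication by the cycle $\sum W[x_k,x_k']\theta_k$ defines an operator $\delta_{W'}$ on $HH(S)$. The contractions $\iota_k$ satisfy $\iota_k\delta_f+\delta_f\iota_k=f(x_k)$. Put
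$$\theta=\sum\theta_k,\qquad H(S)=HH(S)/\theta\, HH(S).$$
This is a direct summand of $HH(S)$, because $\iota_1\theta+\theta\iota_1=1$.

We use the following standard descriptions [Kh, R].

- $H(L)$ and $\overline H(L)$ are the homologies of the cubes formed by $H(S)$ and $H(S)/U$. One has $H(L)\cong\overline H(L)[U]$. The gradings of [DGR] are
$$\mathsf a=w+n-1-2i,\qquad \mathsf q=2(\deg-i)+n-1-w,\qquad \mathsf t=n-1-i-j.\tag{1}$$
- Over $\mathbb Q$, $\overline H_N(L)$ is the homology of the cube formed by $H_*(H(S)/U,\delta_{x^N})$. Its quantum degree is $\mathsf q+N\mathsf a$ and its homological degree is $j$.
- $H_N(L)=\overline H_N(L\sqcup\bigcirc)$, with the split unknot marked.

### 2.2. Floer homology

The *master complex* $\mathcal C$ of a multi-pointed Heegaard diagram for $L$ counts discs with a separate variable for each basepoint $O$ and $X$. We use the orientations of [AE] and three standard facts [OS1, AE, D2].

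- **(F1)** If variables record multiplicities at marked points, then $\partial^2$ is the sum of the monomials of the components of $\Sigma\setminus\boldsymbol\alpha$, minus the same sum for $\boldsymbol\beta$.
- **(F2)** Isotopies and handleslides avoiding the marked points induce homotopy equivalences. These are linear over the variables and preserve relative gradings.
- **(F3)** The hat homology of $S^3$ with $m+1$ basepoints is the homology of an $m$-torus.

For each $X$, substitute $W[U',U'']$ for its variable, where $U',U''$ belong to the two adjacent $O$'s on the link. The result is a complex $CFK_W$.

For $W=0$ this is $CFK^-$. For a knot and $W=Vx$, with $V$ a new variable, it is equivalent to the full complex over $\Bbbk[U,V]$. For $W=x^N$, Dowlin's invariants are [D2, §2]
$$\widehat{HFK}_N(L)=H_*(CFK_W/U),\qquad HFK_N(L)=\widehat{HFK}_N(L\sqcup\bigcirc).$$
For a knot and $N\ge2$, the first is $\widehat{HFK}(K)$ graded by $\mathrm{gr}_N$.

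### 2.3. Algebra

We use the *acyclicity lemma* [PS] in the following form. Let $F_m\to\dots\to F_0$ be a complex of finite free modules over a polynomial ring, with homology supported in codimension at least $m$. Then it resolves $H_0$, and every associated prime of $H_0$ has height $m$.

**Lemma 1.** *Suppose a complex has an auxiliary grading, bounded above, and its differential is $\partial_0$ plus terms of degree $\geq 0$. If $\partial_0$ is exact and of degree $-1$, the complex is acyclic.*

*Proof.* The lowest component of a cycle is a $\partial_0$-cycle, so subtracting a boundary raises the lowest degree. Repeat. ∎

For a finite directed graph $\Gamma$, let $\Bbbk[\Gamma]$ be the subring generated by the edges in the group ring of $H^1(\Gamma;\mathbb Z)$. It is a domain. At each vertex, the product of the incoming edges equals the product of the outgoing edges.

By the usual shortest-path argument, a class has a nonnegative representative exactly when it is nonnegative on every simple directed cycle. This characterizes the monomials of $\Bbbk[\Gamma]$. If $\Gamma'$ is a connected subgraph, then $H^1(\Gamma/\Gamma')$ injects into $H^1(\Gamma)$. Hence the edges outside $\Gamma'$ generate a copy of $\Bbbk[\Gamma/\Gamma']$.

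**Lemma 2.** *Let the edges $p,p'$ form a directed 2-cycle. Grade $T=\Bbbk[\Gamma]$ by the value on this cycle, called the weight.*

1. *$T_0=\Bbbk[\Gamma/\{p,p'\}]$. The Koszul complex $0\to T_{r-2}\to T_{r-1}^2\to T_r\to0$ of $(p,p')$ is exact for $r\ge2$. Its last map is onto for $r=1$.*
2. *The complex $T_0\xrightarrow{p'-p}T_1$ is quasi-isomorphic to $\Bbbk[\Gamma\setminus\{p,p'\}]$ if deleting $p,p'$ creates no new component. Otherwise it is two copies of this ring with zero differential.*

*Proof.* No other simple cycle contains both $p$ and $p'$. So a Laurent monomial $y$ of weight $\ge0$ with $yp,yp'\in T$ lies in $T$. This gives exactness in the middle. The rest of (1) holds because $T$ is a domain generated by edges.

Setting $p=p'=1$ maps the monomials of $T_1$ onto those of $\Bbbk[\Gamma\setminus\{p,p'\}]$. Two have the same image exactly when they differ by a power of $p/p'$. If deletion creates a component, then $p=p'$ and (2) follows. Otherwise $p'-p$ is injective. By convexity each fibre is an unbroken string, whose consecutive members are $yp,yp'$ with $y\in T_0$. This identifies the cokernel. ∎

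## 3. A toric model for the knot Floer complex

Define a plane graph $G$ as follows. Smooth each crossing of $D$, with a vertex $v_L$ between $c$ and $a$ and a vertex $v_R$ between $d$ and $b$. Add two *rungs* $p:v_L\to v_R$ and $p':v_R\to v_L$. Draw $p$ below $p'$ at a positive crossing and above it at a negative crossing.

A simple directed cycle of $G$ is either a rung pair or is *long*, meaning that it runs once clockwise around the braid axis. Put
$$T=\Bbbk[G],\qquad J=\prod_{\text{negative crossings}}(p,p')\ \subset T.$$
In $T$ we have $ap=cp'$ and $bp'=dp$. Let $R$ be the polynomial ring on the edges of $G$.

**The Heegaard diagram.** For each vertex $v$ of $G\subset S^2$, let $\mathcal A_v$ be a disc neighbourhood of its outgoing half-edges, and $\mathcal B_v$ one of its incoming half-edges. Arrange that these discs overlap only in:

- a bigon around the midpoint of each edge;
- a polygon around each vertex, with one *corner* in each angle between an incoming and an outgoing edge.

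Choose a vertex $v_0$, and take $\alpha_v=\partial\mathcal A_v$ and $\beta_v=\partial\mathcal B_v$ for the $m$ vertices $v\ne v_0$. Put an $X$ at the midpoint of each rung and an $O$ at every other midpoint.

Incoming and outgoing edges alternate around $v_L$ at a positive crossing, and around $v_R$ at a negative one. At these vertices the $\beta$-arc crosses over the $\alpha$-arc with the required sign. There are no other crossings, so the diagram represents $L$. Its master complex $\mathcal C$ is free over $R$, with
$$\partial^2=\sum_{\text{crossings}}(a-d)p+(b-c)p'.\tag{2}$$

Also put an auxiliary point $z$ at every vertex. Any combination of $S^2$ and the discs has equal total multiplicities at the $O$'s, the $X$'s and the $z$'s. Since $G$ is connected, a periodic domain vanishing at all these points is zero. Thus the diagram is admissible for each of the three sets, and remains so under moves avoiding them.

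**Theorem 3.** *The master complex is homotopy equivalent to $(F_\bullet,\partial_0+\partial_1+\cdots)$, where $(F_\bullet,\partial_0)$ is the minimal free resolution of $J$ over $R$ and $\partial_k$ maps $F_r$ to $F_{r+2k-1}$.*

In other words, $\mathcal C$ is the Shamash–Eisenbud matrix factorization [E] of $J$ for the potential (2).

*Proof.* Let $\partial_k$ count discs of total multiplicity $k$ at the $z$'s, and put $\mathcal C_0=(\mathcal C,\partial_0)$. The periodic domains avoiding the $z$'s are spanned by the $\mathcal A_v-\mathcal B_v$. Hence $\mathcal C_0$ has a relative *multidegree* in $H^1(G)$.

**Step 1: the grading.** A generator $\mathbf x$ determines a family $Z(\mathbf x)$ of disjoint simple directed cycles avoiding $v_0$. It consists of one of the two intersection points on each edge of $Z(\mathbf x)$, and one corner at each remaining vertex other than $v_0$.

Call an intersection point *left* or *right* according to its side of its edge. For a corner, use the path formed by the two adjacent edges. A *lobe* is a component of $\mathcal A_v\setminus\mathcal B_v$ or of $\mathcal B_v\setminus\mathcal A_v$. Lobes and edge bigons are bigons from a right point to a left point.

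Put $\epsilon(C)=1$ if $v_0$ lies to the left of the cycle $C$, and $\epsilon(C)=-1$ otherwise. For faces $f$ of $G$, define
$$\operatorname{gr}\mathbf x=\#\{\text{right points of }\mathbf x\}+\sum_{C\in Z(\mathbf x)}\epsilon(C),\qquad h_{\mathbf x}(f)=\sum_{\substack{C\in Z(\mathbf x)\\ C\text{ separates }f\text{ from }v_0}}\epsilon(C).$$
We claim that a domain $\phi$ from $\mathbf x$ to $\mathbf y$ satisfies $\mu(\phi)-2n_z(\phi)=\operatorname{gr}\mathbf x-\operatorname{gr}\mathbf y$. If $\phi$ avoids $v_0$, we also claim that its multiplicity in $f$ is $h_{\mathbf x}(f)-h_{\mathbf y}(f)$.

Both claims hold for lobes, edge bigons and periodic domains. So it suffices to check one domain that removes a cycle $C$. Suppose $\epsilon(C)=1$. Let $\mathbf x$ use the right points on the edges of $C$. Let $\mathbf y$ instead use right corners on the right side of $C$.

At the vertices of $C$, retract the discs along the edges not in $C$. This isotopy can be chosen to avoid the $z$'s and keep $\mathbf x,\mathbf y$, so it preserves $\mu$ and $n_z$. The right side of $C$ is now an embedded polygon from $\mathbf x$ to $\mathbf y$ with convex corners. Its interior contains equally many $z$'s and points of $\mathbf x$, so $\mu-2n_z=1$. If $\epsilon(C)=-1$, use left points; the polygon then runs from $\mathbf y$ to $\mathbf x$. This proves the claims.

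In particular, $\partial_k$ changes $\operatorname{gr}$ by $2k-1$, and the functions $h_{\mathbf x}$ filter $\mathcal C_0$.

**Step 2: inverting the variables.** The graded pieces of this filtration are indexed by $Z$. If $Z\neq\emptyset$, choose an edge of $Z$. Give its bigon area zero and all other regions positive area, so that $\mathcal A_v$ and $\mathcal B_v$ have equal area for each $v$. The leading differential for the area filtration counts only this bigon, which pairs off all generators of the piece. So the piece is acyclic whenever the variables are invertible.

Let $\mathcal C^{\le0}$ be the subcomplex where $h_{\mathbf x}\le0$, and $\mathcal C^\emptyset$ its quotient where $Z=\emptyset$. Then
$$\mathcal C_0\longleftarrow\mathcal C^{\le0}\longrightarrow\mathcal C^\emptyset\tag{3}$$
are quasi-isomorphisms once the variables are inverted, or set to $1$. The complex $\mathcal C^\emptyset$ lies in degrees $0,\dots,m$. By (F3), the homology with all variables equal to $1$ occupies exactly these degrees.

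The diagrams for different choices of $v_0$ are related by handleslides avoiding all marked points. By the preceding normalization, the equivalences of (F2) preserve $\operatorname{gr}$.

A positive domain in $\mathcal C^\emptyset$ is a sum of lobes, so the differential there counts single lobes. After inverting the variables, all degree-zero generators are therefore unit multiples of one another in $H_0(\mathcal C^\emptyset)$. This module is nonzero, and each of them generates it.

**Step 3: the length.** Set all variables of $\mathcal C_0$ to zero. We show that the homology lies in degrees $0,\dots,m$.

Take $v_0$ on the outermost circle. Long cycles and negative rung pairs then have $\epsilon=1$, and positive rung pairs have $\epsilon=-1$. The face inside a positive rung pair avoiding $v_0$ is an empty rectangle, running from its two left corners to its two left edge points.

No periodic domains remain, so the multiplicities in all other regions define a filtration. The associated graded differential counts only these disjoint rectangles. Its homology is spanned by the *survivors*: generators containing neither both initial nor both terminal points of any of the rectangles. A survivor has a right point on each positive rung pair in $Z$. Hence it has $\operatorname{gr}\ge0$.

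Now take $v_0$ on the innermost circle. The same argument, with left and right exchanged and with negative rung pairs, gives $\operatorname{gr}\le m$. By Step 2, both bounds hold for every $v_0$.

Cancel the constant entries of $\partial_0$ by Gaussian elimination in $\mathcal C$. This gives $(F_\bullet,\sum\partial_k)$, with $F_\bullet$ minimal and concentrated in degrees $0,\dots,m$.

**Step 4: exactness.** By (F1), discs passing once through the point $z$ at $v$, and through no other $z$, give a null-homotopy on $\mathcal C_0$ for the vertex relation $\prod\mathrm{out}(v)-\prod\mathrm{in}(v)$.

Where no variable vanishes, these relations define the torus with character group $H^1(G)$, of codimension $m$. Consider instead the part of their zero set where exactly a nonempty set $Y$ of variables vanishes. Every vertex touching $Y$ has an outgoing edge in $Y$. The relations at the other vertices are independent equations on a torus, because $G$ is connected. So this part has codimension at least $m+1$.

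By the acyclicity lemma, $F_\bullet$ resolves $H_0(\mathcal C_0)$, and this module embeds in its localization at the variables. By Step 2, that localization is a nonzero cyclic multigraded module over the group ring of $H^1(G)$. It is therefore the group ring itself. Thus $H_0(\mathcal C_0)$ is a $T$-module spanned by Laurent monomials.

**Step 5: the generators.** Take $v_0$ outermost. A survivor of degree zero has only left corners. Its cycles are positive rung pairs, each with exactly one right point. We compute multidegrees one crossing at a time.

At a negative crossing, $v_R$ has two left corners. The lobes containing $p$ and $p'$ reach them from a common right corner, so their multidegrees have ratio $p:p'$.

At a positive crossing with $v_L\neq v_0$, the vertex $v_L$ has an outer left corner and an inner one between the rungs. The lobes containing $a$ and $p'$ show that the inner corner has multidegree $a/p'$ relative to the outer. The rectangle and edge bigons then show that the rung pair with one right point has relative multidegree $ap/p'=c$ or $ap'/p'=a$.

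Call $\mathbf x$ *basic* if it consists of left corners, with the outer one chosen at each positive crossing. After a common shift, the basic generators have the multidegrees of the generators of $J$, and every survivor of degree zero has multidegree in $J$. Hence $H_0(\mathcal C_0)\subset J$.

Finally, a basic $\mathbf x$ is a $\partial_0$-cycle. A generator $\mathbf y$ appearing in $\partial_0\mathbf x$ would have $h_{\mathbf y}\le0$ and $\operatorname{gr}\mathbf y=-1$. So $Z(\mathbf y)$ would be a nonempty family of positive rung pairs, and the domain would have multiplicity one in their faces and zero in the other faces.

Consider $v_L$ in such a pair. Its right corners belong to neither generator, so positivity forces multiplicity zero in all four lobes near $v_L$. The multiplicities around its inner corner are then $1,0,0,0$. This is impossible, since that corner also belongs to neither generator.

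By (3), each basic generator is nonzero in homology. Therefore $H_0(\mathcal C_0)=J$. ∎

## 4. The cube of resolutions

Fix a polynomial $W$, with coefficients in $\Bbbk$ or $\Bbbk[V]$. At each crossing put
$$t=p'-p,\qquad s=\frac{a-d}{p'}=\frac{c-b}{p}.$$
Then $st=\ell$. Multiplication by $s$ maps the part $T_1$ of weight one at this crossing to $T_0$.

These identities also hold in the *local model*
$$Q=\Bbbk[p,\ p',\ a=\lambda p',\ b=\lambda'p,\ c=\lambda p,\ d=\lambda'p']\subset\Bbbk[\lambda,\lambda',p,p'],$$
where $s=\lambda-\lambda'$. This ring maps to $T$, and $Q_0=\Bbbk[a,b,c,d]/(ab-cd)$. Since $W(a)+W(b)$ is a polynomial in $a+b$ and $ab$, there is $g\in Q_0$ with $W(a)+W(b)-W(c)-W(d)=g\ell$. Multiplying by $s$ in $Q$ verifies that
$$W[a,d]\,p'-W[b,c]\,p=tg.\tag{4}$$

Consider two local patterns:
$$\text{smooth: }\ T_0\underset{sg}{\overset{t}{\rightleftarrows}}T_1,\qquad\qquad\text{singular: }\ T_0\underset{g}{\overset{st}{\rightleftarrows}}T_0 .$$
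The left terms have degree $i=1$ and the right terms $i=0$. At a negative crossing use the map $(1,s)$ from smooth to singular. At a positive crossing use the map $(sp,p)$ from singular to smooth. Both commute with the arrows in each direction.

Apply these patterns at all crossings at once, with Koszul signs. Each term is the weight space of $T$ having the indicated weight at every crossing. A resolution $S$ gives a complex $C(S)$ with differential $d'+d''$, the sums of the rightward and the leftward arrows. Its square is $\sum g\ell=0$. Let $C_W(D)$ be the total complex of the resulting cube.

Define $\deg$ by giving rungs degree zero and other edges degree one. Shift the terms so that $d'$ and the cube maps preserve it, leaving the $i=0$ term of the all-smooth resolution unshifted. For $W=x^N$, the map $d''$ raises $\deg$ by $N$.

**Proposition 4.** *The complexes $CFK_W$ and $C_W(D)$ are quasi-isomorphic over the edge variables of $D$, and remain so modulo $U$. Up to overall shifts, the gradings correspond by*
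$$M-2A=i-j,\qquad A=-\deg.\tag{5}$$
*For $W=x^N$, this refers to the combination $\mathrm{gr}_N$.*

*Proof.* Let $\mathcal N$ be the tensor product, over the crossings, of the modules $R\otimes\Lambda(\xi,\xi')$ with differentials
$$(p-W[a,d])\iota_\xi+(p'-W[b,c])\iota_{\xi'}-(a-d)\xi-(b-c)\xi'.$$
Its total curvature is the negative of (2). Theorem 3 gives maps
$$CFK_W\longleftarrow\mathcal C\otimes\mathcal N\simeq F_\bullet\otimes\mathcal N\longrightarrow J\otimes\mathcal N.$$
Both arrows have acyclic cones by Lemma 1. Use the exterior degree for the first and $\operatorname{gr}$ for the second.

We now replace the factors of $J\otimes\mathcal N$ by the cones of the local maps, one crossing at a time. Fix a crossing. Put $r_0=0$ if it is positive and $r_0=1$ if it is negative.

Let $Y_r$ be the sum, over all terms at the other crossings, of the weight spaces having weight $r$ here. Lemma 2(1) applies to the $Y_r$. The current complex is $\bigoplus_{r\ge r_0}Y_r\otimes\Lambda(\xi,\xi')$. Working with Laurent polynomials in each summand, put
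$$Y'=\{y: py,\ p'y\in Y_{r_0}\}.$$
The maps at the other crossings are multiplications by Laurent polynomials of weight zero here, so they respect all the constructions below.

The subspace $Y_{r_0}\oplus Y'\cdot(p'\xi-p\xi')$ is a subcomplex. By (4), its local differential is, up to sign,
$$Y_{r_0}\underset{tg}{\overset{s}{\rightleftarrows}}Y'.\tag{6}$$
On the quotient, $p\iota_\xi+p'\iota_{\xi'}$ is exact by Lemma 2(1). So the quotient is acyclic by Lemma 1, with minus the weight as auxiliary grading.

At a negative crossing, $Y'=Y_0$. Cancelling the identity component in the cone of $(1,s)$ leaves exactly (6).

At a positive crossing, the cone of $(sp,p)$ has terms $Y_0\to Y_0^2\to Y_1$. Up to signs, its maps are $y\mapsto(sty,-spy)$ and $(p,t)$. The second is onto, with kernel $\{(ty,-py):y\in Y'\}$. The first term and this kernel form a subcomplex isomorphic to (6). The quotient is acyclic by Lemma 1.

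All these maps are homogeneous for the gradings (5). All the complexes in the zigzag are flat over $\Bbbk[U]$, so the quasi-isomorphisms persist modulo $U$. ∎

Put $F(S)=H_*(C(S),d')$. Applying Lemma 2 at each crossing gives
$$F(S)\cong H_*\big(\mathcal K(S)\big)\otimes\Lambda(\Bbbk^{\,b_0(S)-1}),\tag{7}$$
where $\mathcal K(S)$ is the Koszul complex over $\Bbbk[S]$ of the forms $\ell$ at the four-valent vertices.

These are Manolescu's groups. Indeed, two monomials with the same class in $H^1(S)$ differ by the coboundary of a function on the vertices. Its successive superlevel sets connect them by the non-local relations of [M]. So $\Bbbk[S]$ is the quotient of the edge ring by those relations.

## 5. Freeness

**Proposition 5.** *The modules $F(S)$, $HH(S)$ and $H(S)$ are finite free $P$-modules.*

*Proof.* View $S$ as a cyclic word in $s_1,\dots,s_{n-1}$. Bivalent vertices can be inserted or removed freely. On $H_*(\mathcal K(S))$ we have $a+b=c+d$ and $ab=cd$ at every four-valent vertex. So symmetric functions in the $n$ variables at a given height act independently of the height.

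Call $S$ *good* if this homology is finite free over $P^{\mathfrak S_n}$. It is then a graded maximal Cohen–Macaulay $P$-module, hence free over $P$. We prove that all words are good, by induction on $n$ and then on length. The case $n=1$ is clear.

**(i) The letter $s_{n-1}$ occurs at most once.** Removing the innermost circle or loop leaves a graph $S'$ on $n-1$ strands, with $\Bbbk[S]=\Bbbk[S'][x_n]$. In the loop case the extra form $\ell$ is zero. Thus $\mathcal K(S)$ is one or two copies of $\mathcal K(S')[x_n]$, and $S$ is good.

**(ii) The word contains $s_ks_k$.** Contract the two parallel edges $e,f$ to obtain a shorter word $S'$. Grading by the exponent of $e$ minus that of $f$ shows that $\Bbbk[S]=\Bbbk[S'][e,f]/(ef-cd)$. The form $e+f-c-d$ is a non-zero-divisor, and the quotient by it is free of rank two over $\Bbbk[S']$. Hence $\mathcal K(S)\simeq\mathcal K(S')^{\oplus2}$, and $S$ is good.

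**(iii) Braid moves preserve goodness.** Suppose $S$ contains $s_ks_{k+1}s_k$. Name its inputs $x_1,x_2,x_3$, its outputs $y_1,y_2,y_3$, and its inner edges $e,f,f'$, so that
$$ef=x_1x_2,\qquad fx_3=f'y_3,\qquad ef'=y_1y_2.$$
Grade $\Bbbk[S]=\bigoplus I_r$ by giving $f,f'$ weight $1$ and $e$ weight $-1$. Then $I_0$ is the ring of the graph with the triangle contracted, and $I_{\le0}=I_0[e]$. Also $I_{\ge0}=\Bbbk[S/e]$, and Lemma 2 applies to the 2-cycle $f,f'$ in $S/e$.

Put $\sigma=x_1+x_2$ and $\tau=\sigma-y_1-y_2$. After an invertible linear change, the three linear forms are
$$u=e+f-\sigma,\qquad u'=f-f'-\tau,\qquad \kappa_1=\tau+x_3-y_3.$$
Let $\kappa_2$ be the second elementary symmetric function of the $x$'s minus that of the $y$'s.

Filter the Koszul complex of $(u,u')$ by weight plus exterior degree. The graded pieces of degree at least $2$ are exact by Lemma 2(1). What remains is $I_{\le-1}\to I_{\le0}^2\to I_{\le1}$. Since $u$ is injective, this is quasi-isomorphic to
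$$I_{\le0}/uI_{\le-1}\xrightarrow{\ u'\ }I_{\le1}/uI_{\le0}.$$
The source is free over $I_0$ on $e-y_3$ and $1$. The target is $I_0\oplus I_1$, with $e\equiv\sigma-f$. In these terms the map is
$$\begin{pmatrix}\kappa_2-\sigma\kappa_1&-\tau\\ \kappa_1f&f-f'\end{pmatrix}.$$
Multiplication by $y_3/f=x_3/f'$ maps $I_1$ to $I_0$. Add this multiple of the second row to the first. The result is $\operatorname{diag}(\kappa_2,f-f')$ plus $\kappa_1$ times an $I_0$-linear map. That last term is null-homotopic after tensoring with the Koszul complex of $\kappa_1$.

So $\mathcal K(S)$ is quasi-isomorphic to a direct sum of two complexes. The first is the Koszul complex over $I_0$ of $\kappa_1,\kappa_2$ and the remaining linear forms. It is the same for $s_ks_{k+1}s_k$ and, by reflection, for $s_{k+1}s_ks_{k+1}$. By Lemma 2(2), the second is one or two copies of $\mathcal K(S')$, where $S'$ has $s_k$ in place of the three letters. Since $S'$ is good by induction, (iii) follows.

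By braid moves and commutations, any word can be made either to contain a square or to contain $s_{n-1}$ at most once. This completes the induction, and (7) gives the claim for $F(S)$.

For $HH(S)$ the same induction is that of [R]. It uses the isomorphisms
$$B_kB_k\cong B_k^{\oplus2},\qquad B_kB_{k+1}B_k\oplus B_{k+1}\cong B_{k+1}B_kB_{k+1}\oplus B_k,$$
which hold over any field, and $HH(S)\cong HH(S')[x_n]^{\oplus2}$ in case (i). Finally, $H(S)$ is a summand of $HH(S)$. ∎

## 6. Comparison with Soergel bimodules

**Theorem 6.** *Over any field there are isomorphisms $\psi:F(S)\to H(S)$ which are linear over the edge variables and commute with the cube maps. They preserve $i$ and raise $\deg$ by $i$. Over $\mathbb Q$ they carry $d''$ to $\pm\delta_{xW'}$.*

The obvious map between the two sides is not an isomorphism [M]. The idea is that $F(S)$ behaves like a module of logarithmic forms, so one must replace $dx/x$ by $dx$.

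*Proof.* Let $\mathbb F$ be the fraction field of $P$. The bimodule $B(S)_{\mathbb F}$ is a sum of copies of $\mathbb F$ with right actions twisted by permutations. Only the untwisted part $B^{\mathrm{id}}$ has Hochschild homology, so
$$HH(S)_{\mathbb F}=B^{\mathrm{id}}\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad\delta_f=\sum f(x_k)\theta_k .$$
Let $\Xi$ be the automorphism of this space given by $\theta_k\mapsto x_k\theta_k$. It commutes with all bimodule maps, and $\Xi\delta_f=\delta_{xf}\Xi$. Put $\eta=\sum\theta_k/x_k$, so that $\Xi\eta=\theta\,\Xi$. The composite
$$\chi:HH(S)_{\mathbb F}\xrightarrow{\ \Xi\ }HH(S)_{\mathbb F}\longrightarrow H(S)_{\mathbb F}$$
is onto, with kernel $\eta\, HH(S)_{\mathbb F}$.

**Step 1: a map $\varphi:HH(S)\to F(S)$.** Take one copy of $Q$ for each crossing. Each edge $e$ of $D$ then has two variables $e^+,e^-$, one at each end. Form the Koszul algebra
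$$\widetilde T=\Big(\bigotimes Q\Big)\otimes\Lambda(\theta_e),\qquad\theta_e\mapsto e^+-e^-.$$
Define $\widetilde C(S)$ like $C(S)$, with $\widetilde T$ in place of $T$. Include this Koszul differential in $d'$. Add $-\sum W[e^+,e^-]\theta_e$ to $d''$, where $e^+$ is the end at which $e$ is outgoing.

We have $Q_1/tQ_0=\Bbbk[a,b]\,p$, with $a=c$ and $b=d$, while $Q_0/\ell$ is the two-strand bimodule $B_k$. Take these cokernels and glue along all edges except the closure edges. This gives a quasi-isomorphism for $d'$,
$$\widetilde C(S)\to B(S)\otimes\Lambda(\theta_1,\dots,\theta_n).$$
It carries the cube maps to those of §2.1, and $d''$ to $\pm\delta_{W'}$.

The map $\widetilde T\to T$ killing all $\theta_e$ therefore induces $\varphi:HH(S)\to F(S)$. It preserves $i$ and $\deg$, commutes with the edge variables and cube maps, and satisfies $d''\varphi=\pm\varphi\delta_{W'}$.

**Step 2: $\varphi$ is onto at each prime $\mathfrak p\subset P$ of height at most one.** Both modules are modules over the finite $P$-algebra $HH_0(S)$. Consider a prime of this algebra lying over $\mathfrak p$. In its residue field, $\{a,b\}=\{c,d\}$ at every crossing, and at most one $x_k$ vanishes. So the vanishing edges form a simple directed cycle of $D$, or there are none. It thus suffices to prove surjectivity after inverting the variables off an arbitrary simple directed cycle $C$.

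Choose an edge $e_0$ of $C$, and let $\widetilde T'\subset\widetilde T$ omit $\theta_{e_0}$. In weight zero, $\widetilde T'$ is quasi-isomorphic to the Koszul complex of the relations $ab-cd$ in the edge ring of $D$ with $e_0$ cut in two.

After localization these relations eliminate variables one at a time. For crossings off $C$, choose a spanning forest rooted on $C$, and solve for the edge leading towards $C$, starting from the leaves. Then go round $C$ from $e_0$, solving for each outgoing edge of $C$.

So the relations form a regular sequence, and their quotient is a domain of dimension $\#\{\text{crossings}\}+1$. It surjects onto the localization of $\Bbbk[D]$, a domain of the same dimension. Hence the two are equal.

At each crossing some edge is invertible, so on both sides the weight-one part is free of rank one over the weight-zero part, on $p$ or $p'$. Thus $\widetilde T'\to T$ is a quasi-isomorphism on all the localized weight spaces used in $C(S)$. It factors through $\widetilde T$, so $\varphi$ is onto.

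**Step 3: $\ker\varphi_{\mathbb F}=\eta\,HH(S)_{\mathbb F}$.** In Step 2, the relation for $e_0$ lies in the ideal of the other relations. Restoring $\theta_{e_0}$ therefore doubles the homology, so $\ker\varphi_{\mathbb F}$ has half the dimension of $HH(S)_{\mathbb F}$. The same is true of $\eta\,HH(S)_{\mathbb F}$, so one inclusion suffices.

The element $\prod x_k^+-\prod x_k^-$ is a telescoping combination of the relations for the closure edges. Because $ab=cd$, it is also a combination of the relations for the other edges. The difference of these two expressions is a $1$-cycle $\zeta\in\widetilde T$ of weight zero. It maps to zero in $T$, and it acts on $HH(S)_{\mathbb F}$ as $\pm x_1\cdots x_n\,\eta$. This gives the inclusion.

**Step 4: $\chi(HH(S)_{\mathfrak p})=H(S)_{\mathfrak p}$ for each prime $\mathfrak p$ of height one.** Suppose first that $\mathfrak p$ contains no $x_k-x_l$. Then $B(S)_{\mathfrak p}$ is a sum of twisted copies of $P_{\mathfrak p}$, and $HH(S)_{\mathfrak p}$ is a sum of copies of $P_{\mathfrak p}\otimes\Lambda(\theta_1,\dots,\theta_n)$. At most one $x_k$ is a nonunit, and the other $\theta$'s generate the exterior algebra modulo $\theta$. The claim follows.

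Now let $\mathfrak p=(x_k-x_l)$, and let $\rho$ be the transposition $(k\,l)$. Then $B(S)_{\mathfrak p}$ is a sum of twisted copies of $P_{\mathfrak p}$ and of $P_{\mathfrak p}\otimes_{P^\rho}P$. To see this, add one factor at a time and move it past the twist, so that it becomes $P\otimes_{P^{\rho'}}P$ for some transposition $\rho'$. If $\rho'\ne\rho$, its root acts invertibly and the factor splits into two twists. If $\rho'=\rho$, we get one or two copies of $P_{\mathfrak p}\otimes_{P^\rho}P$.

The Hochschild homology of each summand is one of the following:

- a torsion module, which is zero by Proposition 5;
- the exterior algebra on all the $\theta$'s;
- the exterior algebra on $\theta_k+\theta_l$, $(x_k-x_l)\theta_k$ and the other $\theta$'s.

All the $x$'s are units at $\mathfrak p$, and
$$\Xi(\theta_k+\theta_l)=x_l(\theta_k+\theta_l)+(x_k-x_l)\theta_k.$$
So $\Xi$ is an automorphism of each of these lattices, proving the claim.

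**Conclusion.** By Steps 2 and 3, there is a unique isomorphism $\psi:F(S)_{\mathbb F}\to H(S)_{\mathbb F}$ with $\psi\varphi=\chi$. By Steps 2 and 4, it maps $F(S)_{\mathfrak p}$ onto $H(S)_{\mathfrak p}$ for every $\mathfrak p$ of height one. By Proposition 5 both modules are free, so each is the intersection of these localizations. Thus $\psi(F(S))=H(S)$. The stated compatibilities follow from those of $\varphi$ and $\Xi$. ∎

## 7. Proofs of the main theorems

### Proof of Theorem B

**(1)** Take $W=0$ and filter $C_W(D)$ by $j$. By Theorem 6, $(E_1,d_1)$ is the cube formed by the $H(S)$, so $E_2=H(L)$. By Proposition 4, the limit is $HFK^-(L)$.

**(2)** Since $F(S)$ is free over $P$, the homology of $C(S)/U$ is $F(S)/U$. So the same filtration modulo $U$ gives $\overline H(K)\Rightarrow\widehat{HFK}(K)$.

The differential $d_{k+1}$ raises $j$ by $k+1$. By (5), it raises $i$ by $k$ and preserves $\deg$ on $F(S)$. That degree corresponds to $\deg-i$ on $H(S)$. By (1), $d_{k+1}$ has degree $(-2k,0,-2k-1)$.

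It remains to fix the shifts in (5). The Euler characteristic of both theories is the symmetrized Alexander polynomial, so $A=-\mathsf q/2$.

After inverting the edge variables, $HFK^-(K)$ lies in $M-2A=0$. In $C_0(D)$, each crossing becomes the Koszul complex of $a-d$, by (6). It lies in degrees $i-j\in\{2,1\}$ at a positive crossing and $i-j\in\{0,-1\}$ at a negative one. The lowest total degree is $w$. The homology there is nonzero, since all the forms $a-d$ vanish when every edge variable is $1$. Hence
$$M-2A=i-j-w=\mathsf t-\mathsf a,\qquad A=-\mathsf q/2.\tag{8}$$
The symmetry $\widehat{HFK}_M(K,A)\cong\widehat{HFK}_{M-2A}(K,-A)$ gives the stated form.

**(3)** Take $W=Vx$. Each $(C(S),d')$ is a complex of free modules with free homology, extended from $\Bbbk[U]$. So it retracts onto $H(S)[V]$. Transfer the rest of the differential by the homological perturbation lemma. The sums are finite because $i$ and $j$ are bounded.

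A transferred term containing $V^k$ satisfies $\Delta i-\Delta j=2k-1$, with $\Delta j\ge0$ and $(k,\Delta j)\ne(0,0)$. Thus every term except the cube differential raises $i$. The homology of the cube differential is $\overline H(K)[U,V]$, which is free, so we can retract once more. The resulting differential strictly raises $i$, that is, strictly lowers $\mathsf a$. Proposition 4 identifies the result with the full knot Floer complex. ∎

### Proof of Theorem A

Take $\Bbbk=\mathbb Q$ and $W=x^N$, and filter $C_W(D)/U$ by $j$. By Proposition 4, the spectral sequence converges to $\widehat{HFK}_N(L)$. Its $E_1$ page is the sum of the groups $H_*(C(S)/U,\,d'+d'')$.

To compute such a group, filter by $\deg$. This filtration is finite in each $\mathrm{gr}_N$-degree. Since $xW'=Nx^N$, Theorem 6 identifies its first page with
$$\big(H(S)/U,\ \pm N\delta_{x^N}\big).$$
This is a complex of finite free $\mathbb Q[x_2,\dots,x_n]$-modules in degrees $0\le i\le n-1$. On it $x_k^N$ is null-homotopic, through a multiple of $\iota_k-\iota_1$. By the acyclicity lemma, its homology lies entirely in degree $i=n-1$.

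So in each $\mathrm{gr}_N$-degree only one filtration level survives, and there are no further differentials. We obtain an isomorphism
$$H_*(C(S)/U,\,d'+d'')\cong H_*(H(S)/U,\,\delta_{x^N})$$
which commutes with the cube maps. Thus $(E_1,d_1)$ is the reduced $\mathfrak{sl}_N$ complex, and $E_2=\overline H_N(L)$.

For a knot, (8) gives
$$\mathrm{gr}_N=-N(M-2A)-2A=(\mathsf q+N\mathsf a)-N\mathsf t,$$
and $\mathsf t=-j$ when $i=n-1$. For a link the same formula holds up to a shift, by (5). The unreduced statement is the reduced statement for $L\sqcup\bigcirc$. ∎
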